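\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bl}{\boldsymbol{l}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp growth estimates for commutators]
{Sharp growth estimates for Calder\'on and Christ--Journ\'e commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Calder\'on commutators, Christ--Journ\'e forms,
mixed norms, Carleson measures}
\subjclass[2020]{42B20, 42B25}

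\begin{abstract}
We determine how the norms of the Calder\'on and Christ--Journ\'e
commutators grow with their order $N$.
The growth is at most $N$ for Calder\'on--Zygmund convolution kernels
on $\R^n$, and at most $N^{1/2}$ for odd kernels.
This improves the bounds $N^2\log^3(2+N)$ of Seeger, Smart and Street
and, for the Hilbert kernel, $N^{1+\eta}$ of Christ and Journ\'e.
The resulting order is exact for every nonzero homogeneous kernel.
We also show that the Calder\'on commutators of real-valued
Lipschitz functions are bounded uniformly in $N$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

For a locally integrable function $a$ on $\R^n$, let
\[
ma(x,y)=\int_0^1 a((1-t)x+ty)\,dt
\]
be its mean over the segment from $x$ to $y$.
The Christ--Journ\'e commutator of order $N\ge1$,
with coefficients $a_1,\dots,a_N\in L^\infty(\R^n)$, is
\[
T[a_1,\dots,a_N]f(x)
=\mathrm{p.v.}\int_{\R^n}K(x-y)\prod_{i=1}^N ma_i(x,y)\,f(y)\,dy .
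\]
We always assume that, for some $0<\delta\le1$,
\begin{equation}\label{CZ}
\begin{gathered}
|K(v)|\le \frac{C_K}{|v|^{n}},\qquad
|K(v+w)-K(v)|\le \frac{C_K|w|^\delta}{|v|^{n+\delta}}
\quad (|w|\le |v|/2),\\
\Big|\int_{\varepsilon_1<|v|<\varepsilon_2}K(v)\,dv\Big|\le C_K
\quad (0<\varepsilon_1<\varepsilon_2<\infty).
\end{gathered}
\end{equation}
The choice $n=1$, $K(v)=1/v$, $a_1=\dots=a_N=A'$
gives the Calder\'on commutator
\[
C_N[A]f(x)=\mathrm{p.v.}\int_{\R}
\frac{(A(x)-A(y))^N}{(x-y)^{N+1}}f(y)\,dy .
\]
Its $L^2$ boundedness is due to Calder\'on \cite{Cal65} for $N=1$
and to Coifman--Meyer \cite{CM} for all $N$.
These operators are the terms in the expansion of the Cauchy integral
on a Lipschitz curve, so the dependence of the norm on $N$ matters.
For $\|A'\|_{L^\infty}\le1$, Calder\'on \cite{Cal77} obtained
the bound $C^N$, and Coifman--McIntosh--Meyer \cite{CMM} the bound $CN^4$.

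To describe the later results, put
$K^\varepsilon=K\one_{\{\varepsilon_1<|v|<\varepsilon_2\}}$
for $\varepsilon=(\varepsilon_1,\varepsilon_2)$,
and let $T^\varepsilon$ be the commutator with kernel $K^\varepsilon$.
For $1<p<\infty$ we set
\[
\Gamma_N(K,p)=\sup_{\varepsilon}\ \sup_{\|a_i\|_{L^\infty}\le1}
\|T^\varepsilon[a_1,\dots,a_N]\|_{L^p\to L^p},
\]
where the $a_i$ are complex-valued.
We write $\Gamma_N^{\R}(K,p)$ if only real-valued $a_i$ are allowed.
These quantities also bound every weak limit of the truncations.
Christ--Journ\'e \cite{CJ} proved the bound $C_\eta N^{1+\eta}$
for the Hilbert kernel and the bound $C_\eta N^{2+\eta}$ for general $K$,
with any $\eta>0$.
Muscalu \cite{Mus} gave another proof of polynomial growth,
treating $C_N$ as a multilinear multiplier of limited smoothness.
Seeger--Smart--Street \cite{SSS} allowed all $N+2$ functions
in the associated form to lie in Lebesgue spaces,
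and obtained the bound $CN^2\log^3(2+N)$.
For $C_N[A]$ with $A$ real, a linear bound is attributed to
Mateu and Verdera; see \cite{Ver,HMP}.
(The last two references are quoted from memory and are not used below.)
The sharp dependence on the Lipschitz constant is known
for the Cauchy integral itself, by Murai \cite{Mur} and David \cite{Dav}.
To our knowledge, the true order of growth of the commutators
has remained open, even for the Hilbert kernel.

Our first theorem gives upper bounds
in the whole range of exponents of \cite{SSS}.

\begin{thm}\label{thm1}
Let $p_0>1$, $p_0\le p_1,\dots,p_{N+2}\le\infty$,
and $\sum_i1/p_i=1$. Then
\[
\sup_\varepsilon\Big|\int_{\R^n}
T^\varepsilon[f_1,\dots,f_N]f_{N+1}(x)\,f_{N+2}(x)\,dx\Big|
\le CN\prod_{i=1}^{N+2}\|f_i\|_{L^{p_i}},
\]
where $C$ depends only on $n$, $\delta$, $C_K$ and $p_0$.
If $K$ is odd, then $CN$ can be replaced by $CN^{1/2}$.
\end{thm}

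Neither power can be lowered.
In fact, the order of growth is determined for every homogeneous kernel.

\begin{thm}\label{thm2}
Let $1<p<\infty$ and $K(v)=\Omega(v/|v|)|v|^{-n}$,
where $\Omega\not\equiv0$ is H\"older continuous on $S^{n-1}$
and has mean zero. Then
\[
\Gamma_N(K,p)\approx
\begin{cases}
N^{1/2} &\text{if $\Omega$ is odd},\\
N &\text{otherwise}.
\end{cases}
\]
The lower bounds hold already for $a_1=\dots=a_N$.
\end{thm}

The examples are complex-valued. This is necessary,
because there is no power growth for real coefficients.

\begin{thm}\label{thm3}
Let $1<p<\infty$.
\begin{enumerate}
\item
If $K$ is odd, and either $n=1$ or $K$ is homogeneous of degree $-n$,
then $\Gamma_N^{\R}(K,p)\lesssim1$.
\item
For every $K$ satisfying \eqref{CZ},
$\Gamma_N^{\R}(K,p)\lesssim\log^2(N+1)$.
\end{enumerate}
\end{thm}

We do not know the optimal bound in (2).
For the Hilbert kernel, the theorems and Remark \ref{pv}
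give the following.

\begin{cor}
Let $1<p<\infty$.
The supremum of $\|C_N[A]\|_{L^p\to L^p}$ over $\|A'\|_{L^\infty}\le1$
is comparable to $N^{1/2}$ for complex-valued $A$,
and to $1$ for real-valued $A$.
\end{cor}

One step of our proof resembles the argument of Miyachi--Shida--Tomita \cite{MST}
for bilinear multipliers.
They measure a symbol in a mixed $L^\infty(L^2)$ norm,
with the supremum in the frequency of the $L^2$ function,
and freeze that frequency at zero.
Plancherel's theorem and an arbitrarily small amount of smoothness
make the error square summable over the scales,
and a Carleson measure estimate handles the frozen term.
Section \ref{sec3} gives a similar argument
for the symbol of the segment mean.
Since it rests on Plancherel's theorem, it applies to the vector
$a=(a_1,\dots,a_N)$ with constants independent of $N$.

The gain in $N$ comes from the following observation.
Let $z$ be the average of $a$ over a cube.
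The number $N-|z|^2$ bounds the total oscillation of $a$
at all scales inside the cube, while the product $z_1\cdots z_N$
is exponentially small in this same number.
Thus the product is small wherever much oscillation remains.

Several other ingredients are borrowed.
The smoothing of segment means and the reduction of commutator bounds
to Carleson measures go back to \cite{CJ},
and our coefficients resemble the $\beta$-numbers of Jones \cite{Jon}.
The examples use separated scales, as in \cite{Bou,Dav,GMS}.
The telescoping of convex functions in Section \ref{sec6}
is the Bellman function method; see \cite{NTV}.

Section \ref{sec2} fixes the notation and states two standard lemmas,
which are proved in the Appendix.
Section \ref{sec3} contains the Carleson estimates for products
of segment means.
Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in
Sections \ref{sec4}, \ref{sec5} and \ref{sec6}.

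\section{Preliminaries}\label{sec2}

The constants implicit in $\lesssim$ and $\approx$ may depend on $n$,
on the kernel and on the exponents.
They never depend on $N$ or $\varepsilon$.
We write $|\cdot|$ for the Euclidean norm, also on $\C^N$,
and $|\cdot|_\infty$ for the maximum norm.
We fix $c_0=1/100$ and an even function $0\le\varphi\in C^\infty(\R^n)$
with integral $1$ and support in $\{|x|\le c_0\}$,
and put $\varphi_j(x)=2^{jn}\varphi(2^jx)$.

Cubes are half-open and parallel to the axes.
For a cube $R$, we denote by $\ell(R)$ its side length,
by $\lambda R$ its concentric dilate,
and by $\av{h}_R$ the average of $h$ over $R$.
Let $\D_k(R)$ consist of the cubes obtained from $R$ by $k$ bisections,
and let $\D(R)=\bigcup_{k\ge0}\D_k(R)$.
The function $\E_{R,k}h$ equals $\av{h}_{R'}$ on each $R'\in\D_k(R)$.
The standard dyadic cubes of side $2^{-j}$ form the family $\D_j$,
and $\D=\bigcup_{j\in\Z}\D_j$.

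Integrating first with $y-x$ fixed, we see that
\begin{equation}\label{mean}
\av{m\phi}_{R\times R}\le2^n\av{\phi}_R
\qquad\text{for }\phi\ge0 .
\end{equation}
For a scalar or vector function $U$ on $R\times R$ and $0<\rho\le1$,
put $\|U\|_R=\av{|U|^2}_{R\times R}^{1/2}$ and
\[
\omega_R(U,\rho)^2=\frac1{\rho^n|R|^3}
\iiint_{\substack{x,y,y'\in R\\ |y-y'|_\infty\le\rho\ell(R)}}
|U(x,y)-U(x,y')|^2\,dx\,dy\,dy' .
\]
If $U$ is symmetric, that is, $U(x,y)=U(y,x)$,
then the triangle inequality gives, for every constant $c$,
\begin{equation}\label{osc}
\omega_R(U,\rho)\lesssim\|U-c\|_R,
\qquad
\|U-\av{U}_{R\times R}\|_R\le2\omega_R(U,1).
\end{equation}
For scalar $U$ we also use its distance from the segment means,
\[
\kappa_R(U)=\inf_{h\in L^\infty(R)}\av{|U-mh|}_{R\times R}.
\]

The Carleson constant of a nonnegative function $c$ of cubes is
\[
\mathcal{C}(c)=\sup_{R_0}\frac1{|R_0|}\sum_{R\in\D(R_0)}c(R)|R|,
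\]
where $R_0$ runs over all cubes.
For $G$ on $\R^n\times\R^n$ we set
\[
B_1(G,\rho)=\mathcal{C}\big(R\mapsto\omega_R(G,\rho)^2\big)^{1/2},
\qquad
B_2(G)=\mathcal{C}\big(R\mapsto\kappa_R(G)\big).
\]
For a nonnegative sequence $c=(c_Q)_{Q\in\D}$, let
\[
\|c\|_{(2)}^2=\sum_{Q\in\D}c_Q^2|Q|,
\qquad
\|c\|_{(\infty)}^2=\sup_{Q_0\in\D}\frac1{|Q_0|}
\sum_{Q\in\D(Q_0)}c_Q^2|Q| .
\]
Note that $\omega_R(G,\rho)\le B_1(G,\rho)$ and $c_Q\le\|c\|_{(\infty)}$.

\begin{lem}\label{kernel}
For each $\varepsilon$ there is a finite decomposition
$K^\varepsilon=K^*+\sum_jK_j$ such that $\|K^*\|_{L^1}\lesssim1$,
$K_j$ is supported in $\{|v|\le c_02^{-j}\}$, and
\begin{gather*}
|K_j(v)|\lesssim2^{jn},\qquad
|K_j(v+w)-K_j(v)|\lesssim2^{jn}(2^j|w|)^\delta,\\
\int K_j(v)\,dv=0,\qquad \int vK_j(v)\,dv=0 .
\end{gather*}
If $K$ is odd, so is every $K_j$.
\end{lem}

\begin{lem}\label{sum}
\begin{enumerate}
\item
If $c$ is a nonnegative function of cubes, then
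$\|(c(3Q)^{1/2})_{Q\in\D}\|_{(\infty)}^2\le3^n\mathcal{C}(c)$.
\item
Let $c_i=(c_{i,Q})_{Q\in\D}$ be at most six nonnegative sequences,
with exponents $p_i\in\{2,\infty\}$, exactly two of which equal $2$.
Call $c_i$ \emph{flat} if either $p_i=\infty$ and $c_{i,Q}\lesssim1$,
or $p_i=2$ and $c_{i,Q}\lesssim\av{|h_i|}_{3Q}$ for some $h_i$
with $\|h_i\|_{L^2}\le1$.
If $i_1\ne i_2$ and $c_i$ is flat for all $i\notin\{i_1,i_2\}$, then
\[
\sum_{Q\in\D}|Q|\prod_ic_{i,Q}
\lesssim\|c_{i_1}\|_{(p_{i_1})}\|c_{i_2}\|_{(p_{i_2})}.
\]
\end{enumerate}
\end{lem}

\section{Basic properties of segment means}\label{sec3}

For fixed $v$, the map $h\mapsto mh(\cdot,\cdot+v)$ is the Fourier
multiplier with symbol $\mu(v\cdot\xi)$, where $\mu(s)=\int_0^1e^{its}dt$.
We have $|\mu(s)|\lesssim(1+|s|)^{-1}$ and $|\mu'|\le1$.
This gives the mixed norm estimates
\begin{gather}
\sup_{\xi}\,(1+|\xi|)\int_{|v|_\infty\le2}|\mu(v\cdot\xi)|^2\,dv
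\lesssim1,\label{mixed1}\\
\sup_\xi\int_{|v|_\infty\le1}
|\mu((v+w)\cdot\xi)-\mu(v\cdot\xi)|^2\,dv\lesssim|w|^{2/3},
\qquad |w|_\infty\le1.\label{mixed2}
\end{gather}
For \eqref{mixed1}, integrate first in the direction of $\xi$.
The integral in \eqref{mixed2} is then
$\lesssim\min\{|w|^2|\xi|^2,|\xi|^{-1}\}\le|w|^{2/3}$.

The case $L=0$ of the next lemma says that the error made by freezing
$mh$ at the constant $\av{h}_R$ is square summable.

\begin{lem}\label{linear}
Let $h\in L^2(R_0;\C^N)$ and $V=\int_{R_0}|h-\av{h}_{R_0}|^2$.
For integers $L\ge0$ and $0<\rho\le1$,
\begin{align}
\sum_{R\in\D(R_0)}\|m(h-\E_{R,L}h)\|_R^2\,|R|&\lesssim2^{-L}V,
\label{lin1}\\
\sum_{R\in\D(R_0)}\omega_R(mh,\rho)^2|R|&\lesssim\rho^{1/3}V.
\label{lin2}
\end{align}
\end{lem}

\begin{proof}
Both sides are sums over the components, so we may assume that $h$
is scalar.
Let $d=d_{R,l}=\E_{R,l+1}h-\E_{R,l}h$, extended by zero outside $R$.
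We claim that
\begin{equation}\label{single}
\begin{split}
|R|^{1/2}\|md\|_R&\lesssim2^{-l/2}\|d\|_{L^2},\\
|R|^{1/2}\omega_R(md,\rho)&\lesssim\rho^{1/6}2^{-l/4}\|d\|_{L^2}.
\end{split}
\end{equation}
By scaling, let $\ell(R)=1$.
Since $d$ has mean zero on each cube of $\D_l(R)$,
Poincar\'e's inequality gives
$|\int d\,\phi|\lesssim2^{-l}\|d\|_{L^2}\|\nabla\phi\|_{L^2}$
for Schwartz functions $\phi$.
Hence $\|(1+|\xi|)^{-1}\widehat d\,\|_{L^2}\lesssim2^{-l}\|d\|_{L^2}$.
By Plancherel's theorem, \eqref{mixed1} and Schwarz's inequality,
\[
\|md\|_R^2\lesssim\int(1+|\xi|)^{-1}|\widehat d(\xi)|^2\,d\xi
\lesssim2^{-l}\|d\|_{L^2}^2 .
\]
Similarly, \eqref{mixed2} gives
$\omega_R(md,\rho)\lesssim\rho^{1/3}\|d\|_{L^2}$.
We also have $\omega_R(md,\rho)\lesssim\|md\|_R$,
and the geometric mean of these two bounds proves \eqref{single}.

On $R$ we have $h-\E_{R,L}h=\sum_{l\ge L}d_{R,l}$.
Thus \eqref{single} and Schwarz's inequality yield
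\begin{align*}
\|m(h-\E_{R,L}h)\|_R^2|R|
&\lesssim2^{-L/2}\sum_{l\ge L}2^{-l/2}\|d_{R,l}\|_{L^2}^2,\\
\omega_R(mh,\rho)^2|R|
&\lesssim\rho^{1/3}\sum_{l\ge0}2^{-l/4}\|d_{R,l}\|_{L^2}^2 .
\end{align*}
For each $l$, orthogonality gives
$\sum_{R\in\D(R_0)}\|d_{R,l}\|_{L^2}^2\le V$. The lemma follows.
\end{proof}

On the closed unit polydisc of $\C^N$ we consider
\[
F(z)=z_1\cdots z_N,\qquad
\sigma(z)=1+N-|z|^2=1+\sum_{i=1}^N(1-|z_i|^2).
\]
The function $\sigma$ is concave and $1\le\sigma\le N+1$.
Let $F_i$, and $F_{ik}$ for $i\ne k$, be the product $F$
with the indicated factors omitted.
Since $|z_i|\le\exp(-(1-|z_i|^2)/2)$, we have
\begin{equation}\label{small}
|F(z)|+|F_i(z)|+|F_{ik}(z)|\lesssim e^{-\sigma(z)/2}.
\end{equation}
We write $F'(z)h=\sum_iF_i(z)h_i$,
$F''(z)(h,h)=\sum_{i\ne k}F_{ik}(z)h_ih_k$, and
\[
\mathcal{R}(\zeta,z)=F(\zeta)-F(z)-F'(z)(\zeta-z).
\]

\begin{lem}\label{taylor}
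For $z,\zeta$ in the closed unit polydisc,
\[
|F(\zeta)-F(z)|^2+|\mathcal{R}(\zeta,z)|
\lesssim N\,\frac{|\zeta-z|^2}{\sigma(z)^2}.
\]
\end{lem}

\begin{proof}
Put $h=\zeta-z$. By concavity, $\sigma(z+th)\ge(1-t)\sigma(z)$
for $0\le t\le1$.
From \eqref{small} and $\sum|h_i|\le N^{1/2}|h|$ we obtain
\begin{align*}
|F(\zeta)-F(z)|&\lesssim N^{1/2}|h|\int_0^1e^{-(1-t)\sigma(z)/2}dt
\lesssim\frac{N^{1/2}|h|}{\sigma(z)},\\
|\mathcal{R}(\zeta,z)|&\lesssim N|h|^2\int_0^1(1-t)e^{-(1-t)\sigma(z)/2}dt
\lesssim\frac{N|h|^2}{\sigma(z)^2}.\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{carleson}
Let $a=(a_1,\dots,a_N)$ with $\|a_i\|_{L^\infty}\le1$,
and let $G=F(ma)$. Then
\[
B_1(G,\rho)\lesssim N^{1/2}\rho^{1/12},\qquad B_2(G)\lesssim N .
\]
\end{prop}

\begin{proof}
Write $z_R=\av{a}_R$. Since $|a|^2\le N$,
\begin{equation}\label{variance}
\av{|a-z_R|^2}_R=\av{|a|^2}_R-|z_R|^2\le\sigma(z_R).
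\end{equation}
Fix $R_0$. For $k\ge0$, let $\mathcal{F}_k$ consist of those
$R\in\D(R_0)$ for which $2^k\le\sigma(z_R)<2^{k+1}$.
The maximal cubes of $\mathcal{F}_k$ are disjoint.
We apply Lemma \ref{linear} on each of them and use \eqref{variance}.
This gives
\[
\sum_{R\in\mathcal{F}_k}\|ma-z_R\|_R^2|R|\lesssim2^k|R_0|,
\qquad
\sum_{R\in\mathcal{F}_k}\omega_R(ma,\rho)^2|R|\lesssim2^k\rho^{1/3}|R_0| .
\]

Let $R\in\mathcal{F}_k$.
The function $h=F(z_R)+F'(z_R)(a-z_R)$ satisfies
$G-mh=\mathcal{R}(ma,z_R)$.
So Lemma \ref{taylor} and \eqref{osc} give
\[
\omega_R(G,\rho)^2+\kappa_R(G)\lesssim N2^{-2k}\|ma-z_R\|_R^2 .
\]
As $\sigma\ge1$, Lemma \ref{taylor} also gives
$\omega_R(G,\rho)^2\lesssim N\omega_R(ma,\rho)^2$.
Summing over $R$ and $k$, we find
\[
B_2(G)\lesssim N\sum_{k\ge0}2^{-k},\qquad
B_1(G,\rho)^2\lesssim N\sum_{k\ge0}\min\{2^{-k},2^k\rho^{1/3}\}
\lesssim N\rho^{1/6}.\qedhere
\]
\end{proof}

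\section{Proof of Theorem \ref{thm1}}\label{sec4}

Put $X_1u(x,y)=u(x)$, $X_2u(x,y)=u(y)$ and $X_3u=X_4u=mu$.
Given a symmetric function $G$ with $|G|\le1$, and $k\in L^1(\R^n)$, let
\[
\Lambda[k](h_1,\dots,h_4)
=\iint k(x-y)G(x,y)\prod_{i=1}^4X_ih_i(x,y)\,dx\,dy .
\]
H\"older's and Minkowski's inequalities, with $x-y$ fixed, show that
\begin{equation}\label{trivial}
|\Lambda[k](h_1,\dots,h_4)|\le\|k\|_{L^1}\prod_i\|h_i\|_{L^{p_i}}
\qquad\text{if }\sum_i\frac1{p_i}=1 .
\end{equation}
The theorem will follow from Proposition \ref{carleson}
and the following criterion, in which $N$ does not appear.

\begin{prop}\label{criterion}
Suppose that $B_1(G,\rho)\le B\rho^\theta$ for $0<\rho\le1$,
where $B\ge1$ and $\theta>0$.
Let $1<p<\infty$, and let $(p_1,\dots,p_4)$ be a permutation of
$(p,p',\infty,\infty)$. Then
\[
|\Lambda[K^\varepsilon](h_1,\dots,h_4)|
\lesssim(B+B_2(G))\prod_i\|h_i\|_{L^{p_i}},
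\]
with a constant that also depends on $\theta$.
If $K$ is odd, the term $B_2(G)$ can be omitted.
\end{prop}

We assume that $\|h_i\|_{L^{p_i}}\le1$.
By \eqref{trivial} we may discard the kernel $K^*$ of Lemma \ref{kernel}.
Define the convolution operators
\[
S_kh=h-\varphi_k*h,\quad P_k=I-S_k^2,\quad
\Delta_k=P_k-P_{k-1},\quad \widetilde\Delta_k=S_{k-1}-S_k .
\]
The kernels of the last three are $L^1$-normalized dilates of fixed even
test functions, supported in $\{|x|\le4c_02^{-k}\}$.
Those of $\Delta_k$ and $\widetilde\Delta_k$ have mean zero, and
$\Delta_k=(S_{k-1}+S_k)\widetilde\Delta_k$.

Let $\bl=(l_1,\dots,l_4)$ be a vector of nonnegative integers.
Call the index $i$ \emph{low} if $l_i=0$, and \emph{high} otherwise.
Suppressing the dependence on $j$, we set $u_i=P_jh_i$ if $i$ is low.
If $i$ is high, we set $u_i=\Delta_{j+l_i}h_i$ and
$\widetilde u_i=\widetilde\Delta_{j+l_i}h_i$; then
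\begin{equation}\label{difference}
u_i=\int\big(\widetilde u_i-\widetilde u_i(\cdot-w)\big)\,
(\varphi_{j+l_i-1}+\varphi_{j+l_i})(w)\,dw .
\end{equation}
Put
\[
\Lambda^{\bl}=\sum_j\Lambda[K_j](u_1,\dots,u_4),\qquad
l=\max_il_i,\qquad l_*=\max\{l_3,l_4\}.
\]
The sum of the $\Lambda^{\bl}$ with $l\le L$ is
$\sum_j\Lambda[K_j](P_{j+L}h_1,\dots,P_{j+L}h_4)$.
It tends to $\sum_j\Lambda[K_j](h_1,\dots,h_4)$ as $L\to\infty$.
Indeed, the sum over $j$ is finite, and for fixed $x-y$ each factor
converges either in $L^{p_i}$ or boundedly almost everywhere.

\subsection{The estimates for $p=2$}\label{sec41}

We shall prove, for some $\eta=\eta(n)>0$, that
\begin{align}
|\Lambda^{\bl}|&\lesssim1+B_1(G,1)+B_2(G)
&&\text{if no index is high},\label{e0}\\
|\Lambda^{\bl}|&\lesssim2^{-l}+B_1(G,2^{-l})
&&\text{if exactly one is high},\label{e1}\\
|\Lambda^{\bl}|&\lesssim2^{-\eta l_*}
&&\text{if at least two are high}.\label{e2}
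\end{align}
The term $B_2(G)$ is absent for odd $K$.
If at least two indices are high and $l>l_*$, we shall also prove
\begin{equation}\label{e3}
|\Lambda^{\bl}|\lesssim2^{2(n+1)l_*}\big(2^{-\delta l}+B_1(G,2^{-l})\big).
\end{equation}

For $Q\in\D_j$ define
\[
\gamma_{i,Q}=2^{-j}\sup_{2Q}|\nabla u_i|,\qquad
\alpha_{i,Q}=\sup_{2Q}|u_i|+\gamma_{i,Q},
\]
and, if $i$ is high,
$\beta_{i,Q}=\|X_iu_i\|_{2Q}+\|X_i\widetilde u_i\|_{2Q}$.
These numbers depend only on the restriction of $h_i$ to $3Q$.
If $i$ is low, then
\begin{equation}\label{low}
\alpha_i\text{ is flat},\qquad\|\gamma_i\|_{(p_i)}\lesssim1 .
\end{equation}
If $i$ is high, then
\begin{equation}\label{high}
\|\alpha_i\|_{(p_i)}\lesssim2^{(n+1)l_i},\qquad
\|\beta_i\|_{(p_i)}\lesssim
\begin{cases}1,&i=1,2,\\2^{-l_i/2},&i=3,4.\end{cases}
\end{equation}
Also, $|u_i|\lesssim1$ whenever $p_i=\infty$.

To check these estimates, first let $p_i=2$.
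By Plancherel's theorem,
$\sum_k\|2^{kn}\psi(2^k\cdot)*h\|_{L^2}^2\lesssim\|h\|_{L^2}^2$
for every test function $\psi$ with mean zero.
This gives the bounds for $\beta_1$ and $\beta_2$.
It gives those for $\gamma_i$ and $\alpha_i$ when combined with
the Sobolev inequality
$\sup_{2Q}|u|^2\lesssim\sum_{|\tau|\le n}
\av{|2^{-j|\tau|}\partial^\tau u|^2}_{2Q}$.
For $i=3,4$, let $\psi$ be the kernel of $\Delta_0$ or of
$\widetilde\Delta_0$.
By \eqref{mixed1}, the corresponding part of $\|\beta_i\|_{(2)}^2$
is at most a constant times
\[
\int\sum_j\frac{|\widehat\psi(2^{-j-l_i}\xi)|^2}{|2^{-j}\xi|}
|\widehat{h_i}(\xi)|^2\,d\xi\lesssim2^{-l_i},
\]
since $|\widehat\psi(\xi)|\lesssim\min\{|\xi|,1\}$.
If $p_i=\infty$, apply the $L^2$ estimates to $h_i\one_{3Q_0}$.

In each case below we split the integral in $x$ over the cubes
$Q\in\D_j$.
All points at which the $u_i$ are evaluated then lie in $2Q$.
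Sequences built from $G$ are given the exponent $\infty$,
and are estimated by Lemma \ref{sum}(1).

\medskip
{\it The case of no high index.}
For a function $U$ of $(x,y)$, write $U_v(x)=U(x+v/2,x-v/2)$.
Then $(mh)_v=A_vh$, where $A_vh(x)=\int_{-1/2}^{1/2}h(x+tv)\,dt$.
For $Q\in\D_j$ and $|w|\le c_02^{-j}$,
\begin{equation}\label{local}
2^{jn}\int_{|v|\le c_02^{-j}}\int_Q|U_v(x+w)|\,dx\,dv
\lesssim|Q|\av{|U|}_{3Q\times3Q}.
\end{equation}
Let $H=\prod_iX_iu_i$. There is a probability measure $\nu$ on
$[-1/2,1/2]^4$ such that $H_v(x)=\int\prod_iu_i(x+t_iv)\,d\nu(t)$.
Put
\[
\overline G=\varphi_j*\int G_{v'}\,\varphi_j(v')\,dv' .
\]
With $(f,g)=\int fg$, the condition $\int K_j=0$ gives
$\Lambda[K_j](u_1,\dots,u_4)=\mathrm{I}+\mathrm{II}+\mathrm{III}$, where
\begin{gather*}
\mathrm{I}=\int K_j(v)\,(H_v-H_0,G_v-\overline G)\,dv,\\
\mathrm{II}=\int K_j(v)\,(H_v,\overline G)\,dv,\qquad
\mathrm{III}=\int K_j(v)\,(H_0,G_v)\,dv .
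\end{gather*}
Let $g_Q=\av{G}_{3Q\times3Q}$, $b_Q=\omega_{3Q}(G,1)$, and
\[
e_Q=\sum_i\gamma_{i,Q}\prod_{k\ne i}\alpha_{k,Q},\qquad
e'_Q=\sum_{i\ne i'}\gamma_{i,Q}\gamma_{i',Q}\prod_{k\ne i,i'}\alpha_{k,Q}.
\]
By \eqref{osc}, we have $\|G-g_Q\|_{3Q}\le2b_Q$, and hence
$|\overline G-g_Q|+2^{-j}|\nabla\overline G|\lesssim b_Q$ on $Q$.
Since $|H_v-H_0|\lesssim e_Q$ on $Q$, \eqref{local} gives
$|\mathrm{I}|\lesssim\sum_{Q\in\D_j}|Q|b_Qe_Q$.

In $\mathrm{II}$, the vanishing moments of $K_j$ allow us to replace
$H_v$ by $\int_0^1(1-\tau)\partial_\tau^2H_{\tau v}\,d\tau$.
In the terms where both derivatives fall on the same $u_i$,
we integrate by parts once in $x$.
Then one derivative falls on some $u_i$, and the other falls on
a different $u_{i'}$ or on $\overline G$. Thus
$|\mathrm{II}|\lesssim\sum_{Q\in\D_j}|Q|(e_Q'+b_Qe_Q)$.

If $K_j$ is odd, then $\mathrm{III}=0$, because $G_v=G_{-v}$.
In general,
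\[
\mathrm{III}=\iint K_j(v)\varphi_j(v')\,(H_0,G_v-G_{v'})\,dv\,dv',
\]
and we write
\[
G_v-G_{v'}=(I-A_{v'})G_v-(I-A_v)G_{v'}+(A_{v'}G_v-A_vG_{v'}).
\]
For the first term we use the identity
\[
(H_0,(I-A_{v'})G_v)
=\int_0^{1/2}\big(H_0(\cdot+tv')-H_0,\;G_v(\cdot+tv')-G_v\big)\,dt .
\]
By \eqref{local} with $U=G-g_Q$, this term contributes
$\lesssim\sum_{Q\in\D_j}|Q|b_Qe_Q$. The same holds for the second term.
Since $A_v$ and $A_{v'}$ commute, the third term does not change on $Q$
if $G$ is replaced by $G-mh$ with $h\in L^\infty(3Q)$.
By \eqref{local}, it therefore contributes
$\lesssim\sum_{Q\in\D_j}|Q|\kappa_{3Q}(G)\prod_i\alpha_{i,Q}$.

We now sum over $j$ and apply Lemma \ref{sum} and \eqref{low}.
The sums containing $b_Qe_Q$ and $e_Q'$ are
$\lesssim B_1(G,1)$ and $\lesssim1$.
In the last sum we split $\kappa_{3Q}(G)$ into two equal factors,
and obtain the bound $CB_2(G)$. This proves \eqref{e0}.

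\medskip
{\it The case of exactly one high index.}
Let $i$ be this index, and let $V=G\prod_{k\ne i}X_ku_k$.
We insert \eqref{difference} and translate both $x$ and $y$ by $w$.
Then $\Lambda[K_j](u_1,\dots,u_4)$ is the integral, against
$(\varphi_{j+l-1}+\varphi_{j+l})(w)\,dw$, of
\[
\iint K_j(x-y)X_i\widetilde u_i(x,y)\big(V(x,y)-V(x+w,y+w)\big)\,dx\,dy .
\]
Here $|w|\le2c_02^{-j-l}$.
For $k\ne i$, the corresponding difference of $X_ku_k$ is
$\lesssim2^{-l}\gamma_{k,Q}$.
For $G$ we move one variable at a time and use its symmetry.
The quadratic mean of $G(x,y)-G(x+w,y+w)$, over $x,y\in2Q$ and over $w$,
is thus $\lesssim\omega_{3Q}(G,2^{-l})$.
By Schwarz's inequality,
\[
|\Lambda^{\bl}|\lesssim\sum_Q|Q|\,\beta_{i,Q}
\Big(\omega_{3Q}(G,2^{-l})\prod_{k\ne i}\alpha_{k,Q}
+2^{-l}\sum_{k\ne i}\gamma_{k,Q}\prod_{k'\ne i,k}\alpha_{k',Q}\Big).
\]
Lemma \ref{sum}, \eqref{low} and \eqref{high} give \eqref{e1}.

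\medskip
{\it The case of at least two high indices.}
Call a pair of high indices \emph{admissible} if it contains every
high index $i$ with $p_i=2$. Such a pair exists.
We have
\begin{equation}\label{absolute}
|\Lambda^{\bl}|\lesssim\sum_Q|Q|\,
\Big\langle\prod_i|X_iu_i|\Big\rangle_{2Q\times2Q}.
\end{equation}
Apply Schwarz's inequality to the factors of an admissible pair,
and bound the other two by their suprema, which are flat.
Lemma \ref{sum} gives $|\Lambda^{\bl}|\lesssim1$.
This is \eqref{e2} if $l_*=0$.

Let $l_*=l_{i_0}\ge1$ with $i_0\in\{3,4\}$.
If $i_0$ belongs to an admissible pair,
the same argument and \eqref{high} give the bound $C2^{-l_*/2}$.
Otherwise $p_{i_0}=\infty$, and the two indices $i<i'$ with exponent $2$
are both high.
Put $q=2+1/(n+1)$ and $1/r=1/2+1/q$, so that $1<r<2$.
We use $L^r$ norms on $2Q\times2Q$ with normalized measure.
If $(i,i')=(1,2)$, the variables separate, and
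$\|X_iu_i\,X_{i'}u_{i'}\|_{L^r}\le\beta_{1,Q}\beta_{2,Q}$.
If $i'\in\{3,4\}$, H\"older's inequality gives
\[
\|X_iu_i\,X_{i'}u_{i'}\|_{L^r}
\le\beta_{i,Q}\,\beta_{i',Q}^{2/q}\,\alpha_{i',Q}^{1-2/q}.
\]
By \eqref{high} and the choice of $q$, we have
$\|\beta_{i'}^{2/q}\alpha_{i'}^{1-2/q}\|_{(2)}\lesssim1$ here.
In both cases,
$\sum_Q|Q|\,\|X_iu_i\,X_{i'}u_{i'}\|_{L^r}\lesssim1$.
On the other hand, $u_{i_0}$ is bounded, so
\[
\|X_{i_0}u_{i_0}\|_{L^{r'}}\lesssim\beta_{i_0,Q}^{2/r'}\lesssim2^{-l_*/r'}.
\]
The fourth factor in \eqref{absolute} is bounded.
This proves \eqref{e2} with $\eta=1/r'$.

For \eqref{e3} we may assume that $l=l_2$; the case $l=l_1$ is the same
with $x$ and $y$ interchanged.
Put $W(x,y)=K_j(x-y)\,(G\cdot mu_3\cdot mu_4)(x,y)$.
We insert \eqref{difference} for $u_2$, and now translate only $y$.
The integrand becomes $u_1(x)\widetilde u_2(y)(W(x,y)-W(x,y+w))$.
For $x\in Q$, it vanishes unless $y\in2Q$, and
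\[
|W(x,y)-W(x,y+w)|\lesssim2^{jn}\alpha_{3,Q}\alpha_{4,Q}
\big(2^{-\delta l}+|G(x,y)-G(x,y+w)|\big).
\]
Schwarz's inequality and
$\omega_{3Q}(G,2^{-l})\le B_1(G,2^{-l})$ give
\[
|\Lambda^{\bl}|\lesssim\big(2^{-\delta l}+B_1(G,2^{-l})\big)
\sum_Q|Q|\,\|X_1u_1\|_{2Q}\,\beta_{2,Q}\,\alpha_{3,Q}\,\alpha_{4,Q}.
\]
Divide $\alpha_3$ and $\alpha_4$ by $2^{(n+1)l_*}$.
By \eqref{low} and \eqref{high}, the two sequences of an admissible pair
then have norms $\lesssim1$, and the other two are flat.
Lemma \ref{sum} proves \eqref{e3}.

\subsection{The other exponents}\label{sec42}

We first combine the estimates above.
Let $\theta_0=\min\{\theta,\delta\}$.
When at least two indices are high, use \eqref{e2} if
$4(n+1)l_*\ge\theta_0l$, and \eqref{e3} otherwise.
Together with \eqref{e1}, this shows that for $p=2$ and some $\eta_2>0$,
\begin{equation}\label{decay2}
|\Lambda^{\bl}|\lesssim B2^{-\eta_2l},\qquad\bl\ne0 .
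\end{equation}

Fix the two bounded functions, and call the other two $f$ and $g$.
Then $\Lambda^{\bl}=(\mathcal{T}f,g)$ with
$\mathcal{T}=\sum_jU_j'T_jU_j$.
Each of $U_j,U_j'$ is of the form $P_{j+k}$ or $\Delta_{j+k}$
with $0\le k\le l$.
By \eqref{trivial}, the operators $T_j$ are uniformly bounded on $L^1$
and $L^\infty$, and $T_j$ enlarges supports by at most $c_02^{-j}$.

Let $f$ have mean zero and support in a cube $R$.
Then $\|U_jf\|_{L^1}\lesssim\min\{1,2^{j+l}\ell(R)\}\|f\|_{L^1}$.
Also, $U_j'T_jU_jf$ vanishes outside $3R$ if $2^{-j}\le\ell(R)$.
Summing over the remaining $j$, we obtain
\[
\int_{\R^n\setminus3R}|\mathcal{T}f|\lesssim(1+l)\|f\|_{L^1}.
\]
The transpose of $\mathcal{T}$ has the same property.
The Calder\'on--Zygmund decomposition, Marcinkiewicz interpolation
and duality (see \cite[Chapter II, \S2]{Stein}) now give
\begin{equation}\label{extrap}
\|\mathcal{T}\|_{L^s\to L^s}\lesssim\|\mathcal{T}\|_{L^2\to L^2}+1+l,
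\qquad1<s<\infty .
\end{equation}
For $\bl=0$, we use \eqref{extrap} and \eqref{e0}.
For $\bl\ne0$, we interpolate between \eqref{decay2} and \eqref{extrap}.
For each $1<p<\infty$ this gives some $\eta_p>0$ with
\begin{equation}\label{decayp}
|\Lambda^{\bl}|\lesssim B2^{-\eta_pl},\qquad\bl\ne0 .
\end{equation}
Summation over $\bl$ proves Proposition \ref{criterion}.

To deduce Theorem \ref{thm1}, we may assume that $p_0\le2$.
The vertices of the polytope
\[
\Big\{t\in\R^{N+2}:0\le t_i\le1/p_0,\ \sum_it_i=1\Big\}
\]
are the permutations of $(1/p_0,1/p_0',0,\dots,0)$.
The logarithm of the norm of a complex multilinear form is convex
in $(1/p_i)_i$, by the multilinear Riesz--Thorin theorem \cite[\S4.4]{BL}.
So it suffices to treat the vertices.

At a vertex, normalize the $f_i$ and take $h_1=f_{N+2}$, $h_2=f_{N+1}$.
Let $h_3,h_4$ be those of $f_1,\dots,f_N$ that have a finite exponent,
completed by the constant $1$ if there are fewer than two.
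Let $a_i=1$ for the indices just used, and $a_i=f_i$ for the other $i\le N$.
The form in the theorem is then $\Lambda[K^\varepsilon](h_1,\dots,h_4)$
with $G=F(ma)$.
Propositions \ref{carleson} and \ref{criterion} complete the proof.
\qed

\section{Proof of Theorem \ref{thm2}}\label{sec5}

Only the lower bounds remain to be proved.
The choice $a_i=1$ shows that $\Gamma_N(K,p)\gtrsim1$,
so we may assume that $N$ is large.
Transposition replaces $K(v)$ by $K(-v)$, so we may assume that $p\ge2$.
Let $\T=\R/\Z$. For $\nu\in\R^n\setminus\{0\}$, put
\[
\mathcal{O}(\nu)=\int_{\nu\cdot\theta>0}\Omega(\theta)\,d\theta,\qquad
\mathcal{E}(\nu)=\int_{S^{n-1}}\Omega(\theta)\log|\nu\cdot\theta|\,d\theta .
\]
These functions are continuous and homogeneous of degree $0$,
and $\mathcal{E}$ has mean zero on the sphere.
The Fourier transform of $\mathrm{p.v.}\,K$ is
$-\mathcal{E}-i\pi\mathcal{O}$ (see \cite[Chapter II, \S4.2]{Stein}).
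Hence $\mathcal{O}\not\equiv0$ if $\Omega$ is odd,
and $\mathcal{E}\not\equiv0$ if it is not.

\subsection{A single scale}

Let $r$ be the $1$-periodic function on $\R$ equal to $-1$ on $[-1/2,0)$
and to $1$ on $[0,1/2)$. Put
\[
b=e^{i\pi r/N}=\cos\frac\pi N+ir\sin\frac\pi N,\qquad
g(s,t)=\big(mb(s,s-t)\big)^N,\qquad q=\cos^N\frac\pi N .
\]
Then $b^N=-1$, and $q^N\to e^{-\pi^2/2}$ as $N\to\infty$.
We have $g(s,t)=-1$ unless $r$ jumps between $s-t$ and $s$.
Also $|mr(s,s-t)|\le1/|t|$. Therefore, uniformly in $N$,
\begin{equation}\label{gbounds}
\|g(\cdot,t)+1\|_{L^2(\T)}\lesssim|t|^{1/2},\qquad
|g(s,t)-q|\le\pi/|t| .
\end{equation}
In particular, the integral
$J_N(s)=\int_0^\infty(g(s,t)-g(s,-t))\,dt/t$ converges in $L^2(\T)$.

\begin{lem}\label{onescale}
The function $J_N$ has mean zero, and
$\lim_{N\to\infty}\|J_N\|_{L^2(\T)}>0$.
For fixed $N$ and $\nu\ne0$, as $\lambda\to\infty$,
\[
\int_{1/\lambda<|v|<\lambda}K(v)g(s,\nu\cdot v)\,dv
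\longrightarrow\mathcal{O}(\nu)J_N(s)+(1+q)\mathcal{E}(\nu)
\quad\text{in }L^2(\T).
\]
\end{lem}

\begin{proof}
The mean is zero because $g(s,-t)=g(s+t,t)$.
By \eqref{gbounds} and dominated convergence, $J_N$ tends in $L^2(\T)$
to the function $J$ defined in the same way from $e^{i\pi\,mr(s,s-t)}$.
Its real part is
\[
\int_0^\infty\big(\cos(\pi\,mr(s,s-t))-\cos(\pi\,mr(s,s+t))\big)\frac{dt}t .
\]
Let $s\to0^+$. The integral over $t>1/4$ tends to zero, since $r$ is odd.
For $t<s$ the integrand vanishes.
For $s<t<1/4$ we have $mr(s,s-t)=2s/t-1$ and $mr(s,s+t)=1$. Hence
\[
\lim_{s\to0^+}\operatorname{Re}J(s)
=\int_0^1(1-\cos2\pi u)\,\frac{du}u>0,
\]
and $J\ne0$.

For the last assertion, write
$g(s,t)=\widetilde g(s,t)+q-(1+q)\one_{\{|t|<1\}}$.
By \eqref{gbounds},
$\int_{\R}\|\widetilde g(\cdot,t)\|_{L^2(\T)}\,dt/|t|<\infty$.
We use polar coordinates $v=\rho\theta$ and $\int\Omega=0$.
The contribution of $\widetilde g$ tends to
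\[
\mathcal{O}(\nu)\int_0^\infty\widetilde g(s,t)\frac{dt}t
-\mathcal{O}(\nu)\int_0^\infty\widetilde g(s,-t)\frac{dt}t
=\mathcal{O}(\nu)J_N(s).
\]
The constant $q$ contributes nothing. For $\lambda>|\nu|$,
\[
\int_{1/\lambda}^\lambda\one_{\{\rho|\nu\cdot\theta|<1\}}\frac{d\rho}\rho
=\log\lambda+\log\min\{\lambda,|\nu\cdot\theta|^{-1}\}.
\]
Thus the contribution of the last term tends to $(1+q)\mathcal{E}(\nu)$.
\end{proof}

\subsection{Superposition of $N$ scales}

Fix $N$ and $\nu_1,\dots,\nu_N\in\Z^n\setminus\{0\}$.
For a large integer $\lambda$, let
\[
b_k(x)=b(\lambda^{2k}\nu_k\cdot x),\qquad a=b_1\cdots b_N,\qquad
\varepsilon=(\lambda^{-2N-1},\lambda^{-1}).
\]
In this subsection the constants $C$ may depend on $N$ and the $\nu_k$,
but not on $\lambda$.

Let $v=|v|\theta$ satisfy $\lambda^{-2k-1}<|v|<\lambda^{-2k+1}$,
where $1\le k\le N$, and consider the segment from $x$ to $x-v$.
For $i>k$, the product $b_1\cdots b_{i-1}$ is a step function
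on this segment with at most $C(1+\lambda^{2i-2}|v|)$ steps.
On each step, the integral of $b_i-\cos(\pi/N)$ with respect to
the parameter $t\in[0,1]$ has modulus at most
$(\lambda^{2i}|\nu_i\cdot v|)^{-1}$.
Note that $\lambda^{2i}|v|\ge\lambda$.
So we can replace $b_N,b_{N-1},\dots,b_{k+1}$ in $ma(x,x-v)$,
in this order, by the constant $\cos(\pi/N)$, with total error at most
\[
C\sum_{i>k}\min\{1,(\lambda|\nu_i\cdot\theta|)^{-1}\}.
\]
The integral of this error over $\theta$ is at most $C\lambda^{-1/2}$.
The functions $b_i$ with $i<k$ are constant on the segment,
except for $x$ in a subset of $\T^n$ of measure at most $C/\lambda$.
Since $b_i^N=-1$, we conclude that
\[
\big(ma(x,x-v)\big)^N
=(-1)^{k-1}q^{N-k}g(\lambda^{2k}\nu_k\cdot x,\lambda^{2k}\nu_k\cdot v)
+\text{error},
\]
where the $L^2(\T^n)$ norm of the error has integral over $\theta$
at most $C\lambda^{-1/2}$.
After integration against $K(v)\,dv$, the total error is at most
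$C\lambda^{-1/2}\log\lambda$.
By Lemma \ref{onescale}, as $\lambda\to\infty$,
\begin{multline*}
T^\varepsilon[a,\dots,a]1(x)\\
=\sum_{k=1}^N(-1)^{k-1}q^{N-k}
\big(\mathcal{O}(\nu_k)J_N(\lambda^{2k}\nu_k\cdot x)
+(1+q)\mathcal{E}(\nu_k)\big)+o(1)
\end{multline*}
in $L^2(\T^n)$.

The functions $J_N(\lambda^{2k}\nu_k\cdot x)$ have mean zero.
Their mutual inner products tend to zero, as one sees by approximating
$J_N$ by trigonometric polynomials.
On $[0,1]^n$ we have $T^\varepsilon1=T^\varepsilon\one_{[-1,2]^n}$.
Since $p\ge2$, it follows that
\begin{equation}\label{lower}
\begin{split}
9^n\,\Gamma_N(K,p)^2\ge{}&
\|J_N\|_{L^2(\T)}^2\sum_{k=1}^Nq^{2(N-k)}|\mathcal{O}(\nu_k)|^2\\
&+\Big|\sum_{k=1}^N(-1)^{k-1}q^{N-k}\mathcal{E}(\nu_k)\Big|^2 .
\end{split}
\end{equation}
Here $q^{N-k}\ge q^N\gtrsim1$.

If $\Omega$ is odd, take all $\nu_k$ equal to a fixed integer vector $\nu$
with $\mathcal{O}(\nu)\ne0$.
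Then \eqref{lower} gives $\Gamma_N(K,p)\gtrsim N^{1/2}$.
If $\Omega$ is not odd, multiply it by a unimodular constant so that
$\operatorname{Re}\mathcal{E}\not\equiv0$.
Since $\mathcal{E}$ has mean zero, there are integer vectors $\nu,\nu'$ with
$\operatorname{Re}\mathcal{E}(\nu)>0>\operatorname{Re}\mathcal{E}(\nu')$.
Take $\nu_k=\nu$ for odd $k$ and $\nu_k=\nu'$ for even $k$.
Then \eqref{lower} gives $\Gamma_N(K,p)\gtrsim N$.
\qed

\begin{rem}\label{pv}
The lower bounds also hold for the principal value operator.
Apply it to $\one_{[-1,2]^n}$ at points of $[0,1]^n$.
The region $|v|>1$ contributes a term bounded independently of $N$.
On $\lambda^{-1}<|v|<1$, the argument above with $k=0$ replaces
$(ma)^N$ by the constant $q^N$, so the contribution is $o(1)$.
For $|v|<\lambda^{-2N-1}$, the function $(ma(\cdot,\cdot-v))^N$
differs from $(-1)^N$ by at most $C(\lambda^{2N}|v|)^{1/2}$ in $L^2(\T^n)$.
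This contribution is $o(1)$ as well.
\end{rem}

\section{Proof of Theorem \ref{thm3}}\label{sec6}

In this section $a$ takes values in $[-1,1]^N$, and $G=F(ma)$.
We use Section \ref{sec4} with $h_3=h_4=1$, $p_1=p'$ and $p_2=p$.

For real $z$, the derivatives of $F$ satisfy bounds independent of $N$.
Put $\epsilon_i=1-z_i^2$, so that $\sum\epsilon_i^2\le\sigma(z)$.
Inserting $1=z_i^2+\epsilon_i$, we find for $h\in\R^N$ that
\begin{align*}
F'(z)h={}&F(z)\,z\cdot h+\sum_i\epsilon_ih_iF_i(z),\\
F''(z)(h,h)={}&F(z)\Big((z\cdot h)^2-\sum_iz_i^2h_i^2\Big)
+2\sum_k\epsilon_kh_kF_k(z)(z\cdot h-z_kh_k)\\
&+\sum_{i\ne k}\epsilon_i\epsilon_kh_ih_kF_{ik}(z).
\end{align*}
By \eqref{small} and $\sum\epsilon_i|h_i|\le\sigma(z)^{1/2}|h|$,
\begin{equation}\label{real}
\begin{split}
|F'(z)h|^2&\lesssim e^{-\sigma(z)/2}\big((z\cdot h)^2+|h|^2\big),\\
|F''(z)(h,h)|&\lesssim e^{-\sigma(z)/4}\big((z\cdot h)^2+|h|^2\big).
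\end{split}
\end{equation}
For a smooth convex function $\Phi$ on $[-1,1]^N$, we write
\[
D_\Phi(\zeta,z)=\Phi(\zeta)-\Phi(z)-\nabla\Phi(z)\cdot(\zeta-z).
\]
This is nonnegative and convex in $\zeta$.
Below, $h$ denotes $\zeta-z$.

\subsection{The uniform bound}

Let $\Phi=e^{-\sigma/2}$, which is convex and satisfies $0<\Phi\le1$.

\begin{lem}\label{bregman}
For $z,\zeta\in[-1,1]^N$, we have
$|F(\zeta)-F(z)|^2\lesssim D_\Phi(\zeta,z)$.
\end{lem}

\begin{proof}
Put $u=(\sigma(z)-\sigma(\zeta))/2=z\cdot h+|h|^2/2$. Then
\[
D_\Phi(\zeta,z)=\Phi(z)\big(e^u-1-u+|h|^2/2\big).
\]
Suppose that $|u|+|h|^2\le1$.
For $0\le t\le1$ we then have $|\sigma(z+th)-\sigma(z)|\le2$ and
$|(z+th)\cdot h|\le|u|+|h|^2$.
So \eqref{real} gives
$|F(\zeta)-F(z)|^2\lesssim\Phi(z)(u^2+|h|^2)\lesssim D_\Phi(\zeta,z)$.
If $|u|+|h|^2>1$, then
\[
D_\Phi(\zeta,z)\gtrsim\Phi(z)(1+e^u)=\Phi(z)+\Phi(\zeta)
\gtrsim|F(z)|^2+|F(\zeta)|^2
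\]
by \eqref{small}.
\end{proof}

Let $n=1$. We shall show that
\begin{equation}\label{oned}
B_1(G,\rho)\lesssim\rho^{1/4}.
\end{equation}
Fix an interval $R_0$.
For $x,y,y'\in R_0$, let $d$ be the diameter of $\{x,y,y'\}$,
and let $e=|y-y'|$.
This triple occurs in $\omega_R(G,\rho)$ only if $R$ contains it and
$|R|\ge\max\{d,e/\rho\}$.
The sum of $|R|^{-2}$ over such $R\in\D(R_0)$ is
$\lesssim d^{-1/2}(e/\rho)^{-3/2}$. Hence
\begin{equation}\label{triple}
\sum_{R\in\D(R_0)}\omega_R(G,\rho)^2|R|\lesssim\rho^{1/2}
\iiint_{R_0^3}\frac{|G(x,y)-G(x,y')|^2}{d^{1/2}e^{3/2}}\,dx\,dy\,dy' .
\end{equation}

The three points span an interval $J=[s,s+d]$.
The middle point splits it into a left part $I$ of length $(1-\tau)d$
and a right part $I'$ of length $\tau d$. Put
\[
Y=|F(\av{a}_I)-F(\av{a}_J)|^2,\qquad
Y'=|F(\av{a}_{I'})-F(\av{a}_J)|^2 .
\]
If $x$ is the left point, the numerator in \eqref{triple} is $Y$,
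and $e=\tau d$.
If $x$ is the right point, it is $Y'$, and $e=(1-\tau)d$.
If $x$ is the middle point, it is at most $2(Y+Y')$, and $e=d$.
Thus the triple integral is at most a constant times
\begin{equation}\label{tau}
\int_0^1\iint_{J\subset R_0}
\Big(\frac{Y}{\tau^{3/2}}+\frac{Y'}{(1-\tau)^{3/2}}\Big)
\frac{ds\,\mathrm{d}d}{d}\,d\tau .
\end{equation}
Since $\av{a}_J=(1-\tau)\av{a}_I+\tau\av{a}_{I'}$,
Lemma \ref{bregman} gives
\[
(1-\tau)Y+\tau Y'\lesssim
(1-\tau)\Phi(\av{a}_I)+\tau\Phi(\av{a}_{I'})-\Phi(\av{a}_J).
\]
Let $\phi(d)$ be the integral of $\Phi(\av{a}_{[s,s+d]})$
over those $s$ for which $[s,s+d]\subset R_0$.
Then $0\le\phi\le|R_0|$.
The integral in $s$ of the last right hand side is at most
$(1-\tau)\phi((1-\tau)d)+\tau\phi(\tau d)-\phi(d)$.
For $0<c<1$ and $0<t_0<|R_0|$,
\[
\int_{t_0}^{|R_0|}(\phi(ct)-\phi(t))\frac{dt}t
\le\int_{ct_0}^{t_0}\phi(t)\frac{dt}t\le|R_0|\log\frac1c .
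\]
Letting $t_0\to0$, we obtain
\[
\iint_{J\subset R_0}\big((1-\tau)Y+\tau Y'\big)\frac{ds\,\mathrm{d}d}d
\lesssim\mathcal{H}(\tau)|R_0|,
\]
where $\mathcal{H}(\tau)=-\tau\log\tau-(1-\tau)\log(1-\tau)$.
The function $\mathcal{H}(\tau)(\tau(1-\tau))^{-3/2}$ is integrable
on $(0,1)$. So \eqref{tau} is $\lesssim|R_0|$,
which proves \eqref{oned}.

By \eqref{oned} and Proposition \ref{criterion},
assertion (1) holds for $n=1$.
If $K(v)=\Omega(v/|v|)|v|^{-n}$ is odd, then $T^\varepsilon f(x)$ equals
\[
\frac12\int_{S^{n-1}}\Omega(\theta)
\int_{\varepsilon_1<|t|<\varepsilon_2}
G(x,x-t\theta)f(x-t\theta)\,\frac{dt}t\,d\theta .
\]
We apply the one-dimensional result on each line parallel to $\theta$,
and then Minkowski's inequality. This completes the proof of (1).

\subsection{The logarithmic bound}

Let $\Psi=-\log\sigma$, which is convex,
and let $\Theta(t)=\min\{|t|,t^2\}$.
Note that $\Theta(t+t')\le4\Theta(t)+4\Theta(t')$.

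\begin{lem}\label{logbregman}
For $z,\zeta,\zeta'\in[-1,1]^N$,
\[
|F(\zeta)-F(z)|^2+|\mathcal{R}(\zeta,z)|
\lesssim D_\Psi(\zeta',z)+N|\zeta-\zeta'|^2 .
\]
\end{lem}

\begin{proof}
Write $\sigma=\sigma(z)$, $t=z\cdot h/\sigma$, $r=|h|^2/\sigma$,
and $D(\zeta,z)=\Theta(t)+r$.
We first bound the left hand side by $CD(\zeta,z)$.

If $|t|+r\le1/4$, then for $0\le\tau\le1$ we have
$\sigma(z+\tau h)\ge\sigma/2$ and $|(z+\tau h)\cdot h|\le\sigma(|t|+r)$.
By \eqref{real} and Taylor's formula, the left hand side is
\[
\lesssim e^{-\sigma/8}\big(\sigma^2(|t|+r)^2+\sigma r\big)\lesssim t^2+r
=D(\zeta,z).
\]
If $|t|+r>1/4$, then $D(\zeta,z)\gtrsim1+|t|+r$.
Here it suffices to use $|F|\le1$ and the bound
$|F'(z)h|\lesssim|t|+r^{1/2}$, which follows from \eqref{real}.

Next, $|z|^2\le N$ and $\sigma\ge1$ give
$D(\zeta,z)\lesssim D(\zeta',z)+N|\zeta-\zeta'|^2$.
It remains to show that $D\lesssim D_\Psi$.
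With $u=2t+r=1-\sigma(\zeta)/\sigma<1$,
\[
D_\Psi(\zeta,z)=\big(-\log(1-u)-u\big)+r
\gtrsim\Theta(u)+r\gtrsim\Theta(t)+r .\qedhere
\]
\end{proof}

Fix $R_0$ and an integer $L\ge1$.
For $R\in\D(R_0)$, apply Lemma \ref{logbregman} with $z=\av{a}_R$,
$\zeta=ma$ and $\zeta'=m(\E_{R,L}a)$.
Jensen's inequality on each segment and \eqref{mean} give
\[
\av{D_\Psi(m(\E_{R,L}a),z)}_{R\times R}
\lesssim\av{D_\Psi(\E_{R,L}a,z)}_R
=\av{\Psi(\E_{R,L}a)}_R-\Psi(\av{a}_R).
\]
Hence, as in the proof of Proposition \ref{carleson},
\[
\omega_R(G,\rho)^2+\kappa_R(G)\lesssim
\av{\Psi(\E_{R,L}a)}_R-\Psi(\av{a}_R)+N\|m(a-\E_{R,L}a)\|_R^2 .
\]
We multiply by $|R|$ and sum over $R$.
The first two terms give $\sum_{k\ge0}(\psi_{k+L}-\psi_k)$,
where $\psi_k=\int_{R_0}\Psi(\E_{R_0,k}a)$.
Since $-\log(N+1)\le\Psi\le0$, this sum is at most $L|R_0|\log(N+1)$.
By \eqref{lin1}, the last term gives at most $CN^22^{-L}|R_0|$.
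Choosing $2^L\approx N^2$, we obtain
\begin{equation}\label{logcarl}
B_1(G,\rho)^2+B_2(G)\lesssim\log^2(N+1),\qquad0<\rho\le1 .
\end{equation}

We return to the forms $\Lambda^{\bl}$.
Since $h_3=h_4=1$, they vanish unless $l_3=l_4=0$.
For a new integer $L\ge1$, the sum of those with $l\le L$ is
\[
\sum_j\Lambda[K_j](P_{j+L}h_1,P_{j+L}h_2,1,1).
\]
By \eqref{e0}, \eqref{e1}, \eqref{e2} and \eqref{logcarl},
its norm on $L^2\times L^2$ is
\[
\lesssim\log^2(N+1)+L\log(N+1)+L^2 .
\]
The estimate \eqref{extrap} applies to this sum with $l=L$,
so the same bound holds on $L^{p'}\times L^p$.
By \eqref{decayp} and Proposition \ref{carleson},
the remaining forms contribute at most
$CN^{1/2}\sum_{l>L}l\,2^{-\eta_pl}$.
This is $\lesssim1$ if $L$ is a sufficiently large multiple of $\log(N+1)$.
Assertion (2) follows.
\qed

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{kernel}]
Let $\chi$ be a smooth radial function, equal to $1$ for $|v|\le c_0/2$
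and to $0$ for $|v|\ge c_0$.
Put $K_j^0(v)=K(v)(\chi(2^jv)-\chi(2^{j+1}v))$.
Choose $j_0\le j_1$ with $2^{-j_0}\approx\varepsilon_2$ and
$2^{-j_1}\approx\varepsilon_1$.
The difference $K^\varepsilon-\sum_{j=j_0}^{j_1}K_j^0$ is supported
in two annuli of bounded ratio, so its $L^1$ norm is $\lesssim1$.
For $j_0\le j\le j_1+1$, let
\[
s_j=\sum_{i=j}^{j_1}\int K_i^0(v)\,dv,\qquad
t_j=\sum_{i=j}^{j_1}\int vK_i^0(v)\,dv,
\]
where empty sums are zero.
The same comparison with a sharp truncation and \eqref{CZ} give
$|s_j|\lesssim1$. The size condition gives $|t_j|\lesssim2^{-j}$.
The function $\eta_j=s_j\varphi_j-t_j\cdot\nabla\varphi_j$
has integral $s_j$ and first moment $t_j$. Hence
\[
K_j=K_j^0-\eta_j+\eta_{j+1},\qquad j_0\le j\le j_1,
\]
has the required support, bounds and vanishing moments.
Moreover, $\sum_jK_j=\sum_jK_j^0-\eta_{j_0}$ and
$\|\eta_{j_0}\|_{L^1}\lesssim1$.
If $K$ is odd, then $s_j=0$, and $K_j$ is odd.
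\end{proof}

\begin{proof}[Proof of Lemma \ref{sum}]
Part (1) uses the three lattice theorem; see \cite{LN}.
The cubes $3Q$ with $Q\in\D$ are the cubes $2^{-j}(k+[0,3)^n)$
with $j\in\Z$ and $k\in\Z^n$.
Divide them into $3^n$ classes according to $(-1)^jk$ modulo $3$.
Within a class, the cubes of a given size tile $\R^n$,
and bisection preserves the class.
The cubes $3Q$ with $Q\in\D(Q_0)$ lie in $3Q_0$.
Summing over the descendants of the maximal ones in each class, we get
$\sum_{Q\in\D(Q_0)}c(3Q)|3Q|\le3^n\mathcal{C}(c)|3Q_0|$.

For (2), recall Carleson's inequality
\[
\sum_Qc_Q^2|Q|\inf_Q\phi\le\|c\|_{(\infty)}^2\int\phi,\qquad\phi\ge0,
\]
which follows by considering the maximal dyadic cubes in each level set
of $\phi$.
Take $\phi=(Mh)^2$, where $M$ is the Hardy--Littlewood maximal operator.
This gives
\[
\|(c_Q\av{|h|}_{3Q})_Q\|_{(2)}\lesssim\|c\|_{(\infty)}\|h\|_{L^2}.
\]
The number of indices in $\{i_1,i_2\}$ with exponent $\infty$ equals
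the number of other indices with exponent $2$.
Match each of the former with one of the latter,
and apply the last estimate to each matched pair.
Schwarz's inequality completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL}
J. Bergh and J. L\"ofstr\"om,
\emph{Interpolation Spaces. An Introduction}, Springer, 1976.

\bibitem{Bou}
J. Bourgain,
Some remarks on Banach spaces in which martingale difference sequences
are unconditional, Ark. Mat. 21 (1983), 163--168.

\bibitem{Cal65}
A. P. Calder\'on,
Commutators of singular integral operators,
Proc. Nat. Acad. Sci. U.S.A. 53 (1965), 1092--1099.

\bibitem{Cal77}
A. P. Calder\'on,
Cauchy integrals on Lipschitz curves and related operators,
Proc. Nat. Acad. Sci. U.S.A. 74 (1977), 1324--1327.

\bibitem{CJ}
M. Christ and J.-L. Journ\'e,
Polynomial growth estimates for multilinear singular integral operators,
Acta Math. 159 (1987), 51--80.

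\bibitem{CMM}
R. R. Coifman, A. McIntosh and Y. Meyer,
L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$
pour les courbes lipschitziennes,
Ann. of Math. 116 (1982), 361--387.

\bibitem{CM}
R. R. Coifman and Y. Meyer,
Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires,
Ann. Inst. Fourier 28 (1978), 177--202.

\bibitem{Dav}
G. David,
Une minoration de la norme de l'op\'erateur de Cauchy sur les graphes
lipschitziens, Trans. Amer. Math. Soc. 302 (1987), 741--750.

\bibitem{GMS}
S. Geiss, S. Montgomery-Smith and E. Saksman,
On singular integral and martingale transforms,
Trans. Amer. Math. Soc. 362 (2010), 553--575.

\bibitem{HMP}
J. Hern\'andez, J. Mateu and L. Prat,
$L^2$-boundedness of the $n$-th Calder\'on commutator on Lipschitz graphs,
preprint.

\bibitem{Jon}
P. W. Jones,
Square functions, Cauchy integrals, analytic capacity, and harmonic measure,
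Lecture Notes in Math. 1384, Springer, 1989, 24--68.

\bibitem{LN}
A. K. Lerner and F. Nazarov,
Intuitive dyadic calculus: the basics,
Expo. Math. 37 (2019), 225--265.

\bibitem{MST}
A. Miyachi, N. Shida and N. Tomita,
Limited smoothness conditions with mixed norms for bilinear Fourier
multipliers, arXiv preprint, December 2019.

\bibitem{Mur}
T. Murai,
\emph{A Real Variable Method for the Cauchy Transform, and Analytic Capacity},
Lecture Notes in Math. 1307, Springer, 1988.

\bibitem{Mus}
C. Muscalu,
Calder\'on commutators and the Cauchy integral on Lipschitz curves
revisited II. The Cauchy integral and its generalizations,
Rev. Mat. Iberoam. 30 (2014), 1089--1122.

\bibitem{NTV}
F. Nazarov, S. Treil and A. Volberg,
The Bellman functions and two-weight inequalities for Haar multipliers,
J. Amer. Math. Soc. 12 (1999), 909--928.

\bibitem{SSS}
A. Seeger, C. K. Smart and B. Street,
Multilinear singular integral forms of Christ--Journ\'e type,
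Mem. Amer. Math. Soc. 257 (2019), no. 1231.

\bibitem{Stein}
E. M. Stein,
\emph{Singular Integrals and Differentiability Properties of Functions},
Princeton University Press, 1970.

\bibitem{Ver}
J. Verdera,
Birth and life of the $L^2$ boundedness of the Cauchy integral
on Lipschitz graphs, survey, 2021.

\end{thebibliography}

\end{document}
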